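\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\def\CC{\mathbb{C}} \def\QQ{\mathbb{Q}} \def\RR{\mathbb{R}}
\def\cX{\mathcal{X}} \def\cY{\mathcal{Y}} \def\cD{\mathcal{D}}
\def\cM{\mathcal{M}} \def\cR{\mathcal{R}}
\def\fa{\mathfrak{a}} \def\fb{\mathfrak{b}} \def\fc{\mathfrak{c}}
\def\fe{\mathfrak{e}} \def\ff{\mathfrak{f}} \def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}} \def\fn{\mathfrak{n}} \def\fp{\mathfrak{p}}
\def\sA{\mathsf{A}} \def\sB{\mathsf{B}}
\def\N{\mathrm{N}} \def\half{\tfrac12}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{On the non-vanishing of $L(\half,\chi)$\\ for quadratic characters of an arbitrary number field}
\author{Claude}
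\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that, over every number field, at least $\frac78$ of the quadratic Hecke $L$-functions are non-zero at the central point. The result is unconditional, and remains true when the characters are prescribed at finitely many places. It follows that $L(\frac12,\rho_K)\neq0$ for at least $\frac78$ of the quartic $D_4$-fields $K$ ordered by discriminant, where $\rho_K$ is the associated two-dimensional Artin representation.
\end{abstract}

\section{Introduction}

{\bf Statement of the main results.} Let $F$ be a number field, and let $\cX$ be the group of characters $\chi$ of its idele class group with $\chi^2=1$. This paper concerns the central values of the Hecke $L$-functions $L(s,\chi)$, $\chi\in\cX$. A non-trivial $\chi$ corresponds to a quadratic extension $K/F$, and then
\[
L(s,\chi)=\zeta_K(s)/\zeta_F(s).
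\]
The root number is therefore always $1$, and one expects $L(\half,\chi)$ to be non-zero for almost all $\chi$. We order $\cX$ by the norm $q(\chi)$ of the conductor $\ff_\chi$.

\begin{thm}\label{A} --- Let $F$ be any number field and $\Sigma$ a finite, possibly empty, set of places of $F$. For each $v\in\Sigma$ fix a character $\chi_v^0$ of $F_v^\times$ of order at most two, and put
\[
\cX_\Sigma(Q)=\{\chi\in\cX:\ q(\chi)\le Q,\ \chi_v=\chi_v^0\text{ for all }v\in\Sigma\}.
\]
Then $\#\cX_\Sigma(Q)$ is asymptotic to a positive multiple of $Q$, and
\[
\liminf_{Q\to\infty}\ \frac{\#\{\chi\in\cX_\Sigma(Q):\ L(\half,\chi)\ne0\}}{\#\cX_\Sigma(Q)}\ \ge\ \frac78 .
\]
\end{thm}

The asymptotic for $\#\cX_\Sigma(Q)$ is classical, see \cite{Wr}. Since the theorem places no restriction on $F$, it can be summed over base fields. This gives non-vanishing in complete families of non-abelian Artin $L$-functions over $\QQ$.

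\begin{thm}\label{B} --- Let $2\le n\le5$, and consider the towers $\QQ\subset F\subset K\subset\overline{\QQ}$ with $[F:\QQ]=n$, $[K:F]=2$ and $|\mathrm{disc}\,K|\le X$. As $X\to\infty$, the function $\zeta_K(s)/\zeta_F(s)$ is non-zero at $s=\half$ for a proportion at least $\frac78-o(1)$ of these towers. In particular, $L(\half,\rho_K)\ne0$ for at least $\frac78-o(1)$ of the quartic $D_4$-fields with $|\mathrm{disc}\,K|\le X$, where $\rho_K$ is the two-dimensional irreducible representation of the Galois group.
\end{thm}

\vskip5pt
{\bf Relation to previous work.} For $F=\QQ$, Chowla conjectured that no central value in this family vanishes. Jutila's moments \cite{Ju} give $\gg Q/\log Q$ non-zero values, and Soundararajan \cite{So} obtained the proportion $\frac78$ for the discriminants $8d$. Gao \cite{Ga} carried Soundararajan's argument over to $\QQ(i)$. Over a general field the literal analogue of Chowla's conjecture is false: a quaternion field of root number $-1$ is a quadratic extension of its biquadratic subfield with $L(\half,\chi)=0$, see \cite{Fr}. In the positive direction, the double Dirichlet series of Friedberg, Hoffstein and Lieman \cite{FHL} and the large sieve of Goldmakher and Louvel \cite{GL} lead to $\gg Q^{1-\epsilon}$ non-zero values. We know of no earlier result giving a positive proportion for every $F$.

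For characters of higher order, positive proportions were obtained in \cite{DFDS} and \cite{CFD} over $\QQ(\sqrt{-3})$ and $\QQ(i)$. The work closest to ours in method is that of Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP}. They use multiple Dirichlet series to prove a positive proportion for characters of order $r\ge3$, over fields containing the $2r$-th roots of unity. Over function fields, non-vanishing for almost all quadratic characters has been proved by $2$-adic methods \cite{KPS,Sh}.

Under the Riemann hypothesis for Dirichlet $L$-functions, \"Ozl\"uk and Snyder \cite{OS} reach the proportion $\frac{15}{16}$ over $\QQ$. A proof of that hypothesis has recently been announced, see \cite[Section~6.2]{Gu}. It would not cover our family for $F\neq\QQ$, as almost all quadratic extensions of such a field are non-abelian over $\QQ$. The zero-free half-planes obtained for general Hecke $L$-functions \cite{Li} do not reach the central point. We use none of these results, and no information on zeros in the critical strip.

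\vskip5pt
{\bf Overview of the argument.} As in \cite{So}, we compare mollified first and second moments. To reach $\frac78$, the mollifier must be allowed any length $Q^\theta$ with $\theta<\half$. In \cite{So,Ga} the second moment is computed by a square-free sieve, Poisson summation over the ring of integers, and a separate evaluation of off-diagonal main terms. We proceed differently.

In Section \ref{Series} we construct multiple Dirichlet series of types $A_2$ and $A_3$ as sums over $\cX$. Their local factors are those of Bump, Friedberg and Hoffstein \cite{BFH} and of Chinta and Gunnells \cite{CG}, and they are continued by Bochner's theorem as in \cite{DGH}. The usual interchange of summations is replaced by Poisson summation on the group $\cX$ itself, a tool familiar from the counting of abelian extensions \cite{Wr,FLN}. Units and ideal classes then need no special treatment, and the bad places enter only through an arbitrary function on a finite group. All main terms come from one residue and its reflections, and we evaluate them in the manner of Conrey and Snaith \cite{CS}.

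Section \ref{Sieve} bounds the error terms. We split each local factor into three components and estimate these separately, as Diaconu and Whitehead do in \cite[Section~3]{DW}. The main point is Proposition \ref{meansquare}: after four reflections, the square of the mollifier is still close enough to a product of two Dirichlet polynomials for the large sieve to apply.

The theorems are deduced in Section \ref{Proofs}. Our series contain extra terms, which correspond to non-fundamental discriminants. They need not be sieved out. In the second moment they are non-negative, and their total weight tends to zero as the set of bad places grows.

\begin{rem}
For $F=\QQ$ and $F=\QQ(i)$ we recover the known constant and do not improve it. The rate of convergence in Theorem \ref{A} is not uniform in $F$, and Theorem \ref{B} does not require it to be.
\end{rem}

\section{The Multiple Dirichlet Series}\label{Series}

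{\bf Definitions.} Let $D$ be the absolute value of the discriminant of $F$. For a prime ideal $\fp$ we write $p=\N\fp$. The letter $S$ denotes a finite set of places containing those above $2$ and $\infty$. A superscript $S$ indicates that the Euler factors in $S$ are omitted, $\zeta$ stands for $\zeta_F$, and $\kappa_S$ is the residue of $\zeta^S$ at $1$.

For a place $v$, let $X_v$ be the group of characters of $F_v^\times$ of order at most two. For $\chi\in X_v$, let $L_v(s,\chi)$ be the usual local factor and $q_v(\chi)$ the norm of the conductor, with $q_v=1$ for $v\mid\infty$. We put $\chi(\fp)=0$ if $\chi$ is ramified at $\fp$. The Hilbert symbol identifies $X_v$ with $F_v^\times/F_v^{\times2}$, and gives a perfect symmetric pairing $\langle\ ,\ \rangle$ on $X_v$. For a function $h$ on $X_v$ put
\[
\widehat h(\eta)=(\#X_v)^{-1/2}\sum_{\chi\in X_v}h(\chi)\langle\chi,\eta\rangle ,
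\]
and similarly on $X_S=\prod_{v\in S}X_v$. The image of $\chi\in\cX$ in $X_S$ is denoted by $\chi_S$.

For $\fp\nmid2$, the group $X_\fp$ consists of two unramified and two ramified characters. We write $(e,o,r)$ for the function equal to $e+o\,\chi(\fp)$ on the former and to $r$ on the latter. The tame Hilbert symbol gives
\begin{equation}\label{swap}
(e,o,r)^{\wedge}=(e,r,o).
\end{equation}

\begin{lem}\label{poisson} --- Let $h$ be a function on $X_S$. For $\fp\notin S$ let $H_\fp=(e_\fp,o_\fp,r_\fp)$, where $\sum_\fp(|e_\fp-1|+|o_\fp|+|r_\fp|)<\infty$. Then
\[
\sum_{\chi\in\cX}h(\chi_S)\prod_{\fp\notin S}H_\fp(\chi_\fp)=\sum_{\chi\in\cX}\widehat h(\chi_S)\prod_{\fp\notin S}\widehat H_\fp(\chi_\fp),
\]
and both sides converge absolutely.
\end{lem}

\begin{proof}
Let $S'\supset S$ be so large that the ring of $S'$-integers is principal. The characters in $\cX$ unramified outside $S'$ correspond to the $S'$-units modulo squares, so they form a group of order $2^{\#S'}$. This group injects into $X_{S'}$, because the $S'$-class group is trivial. Its image is isotropic by Hilbert reciprocity. Since $\#X_{S'}=\prod_{v\in S'}4/|2|_v=4^{\#S'}$, the image is its own annihilator. Poisson summation on $X_{S'}$ now gives the identity with the products restricted to $\fp\in S'$ and the sums restricted to $\chi$ unramified outside $S'$.

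The terms on the two sides are $\ll\prod|r_\fp|$ and $\ll\prod|o_\fp|$ respectively, the products being over the primes outside $S$ at which $\chi$ ramifies. Each set of such primes arises from a bounded number of $\chi$. We may thus let $S'$ exhaust all places, by dominated convergence.
\end{proof}

Let $k\in\{1,2\}$ and $s=(s_1,\dots,s_k)$. For $\fp\nmid 2$ put
\[
x_i=p^{-s_i},\qquad z=p^{-w},\qquad m=x_1x_2,
\]
with the convention that $x_2=0$ when $k=1$. For $\xi\in\{0,\pm1\}$ define polynomials $P_j$ by
\begin{equation}\label{Pj}
\sum_{j\ge0}P_j(x,\xi)T^j=\frac{1-\xi xT}{(1-T)(1-px^2T)} .
\end{equation}
These are the correction factors in Zagier's $L$-series \cite{Za}. For $\chi\in X_\fp$ and $\xi=\chi(\fp)$, set
\begin{equation}\label{Hdef}
H_\fp(\chi;s,w)=\frac{q_\fp(\chi)^{-w}}{(1-\xi x_1)(1-\xi x_2)(1-pmz^2)}\sum_{j\ge0}P_j(x_1,\xi)P_j(x_2,\xi)z^{2j}.
\end{equation}
As a function of $j$, $P_j(x,\xi)$ is a linear combination of $1$ and $(px^2)^j$. Summing the four geometric series, we find
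\begin{equation}\label{H}
H_\fp(\chi;s,w)=q_\fp(\chi)^{-w}\,\frac{(1+\xi^2mz^2)(1+pmz^2)-\xi(x_1+x_2)(1+pm)z^2}{(1-\xi x_1)(1-\xi x_2)\,\Delta},
\end{equation}
where $\Delta=(1-z^2)(1-px_1^2z^2)(1-px_2^2z^2)(1-p^2m^2z^2)$. Hence $(1-x_1^2)(1-x_2^2)\Delta H_\fp=(e,o,r)$ with
\begin{align*}
e&=(1+m)(1+mz^2)(1+pmz^2)-(x_1+x_2)^2(1+pm)z^2,\\
o&=(x_1+x_2)(1-z^2)(1-pm^2z^2),\\
r&=z(1+pmz^2)\big((1+m)^2-(x_1+x_2)^2\big).
\end{align*}
Put $\Delta'=(1-x_1^2)(1-x_2^2)\Delta/(1-z^2)$. Applying \eqref{swap} and factoring $1+\xi z$ out of $e+\xi r$, we obtain
\begin{equation}\label{Hhat}
\widehat H_\fp(\chi;s,w)=
\begin{cases}
\dfrac{(1+m)(1+pmz^2)(1+\xi mz)-\xi(x_1+x_2)^2z(1+\xi pmz)}{(1-\xi z)\,\Delta'}&\text{if }\xi=\pm1,\\[10pt]
\dfrac{(x_1+x_2)(1-pm^2z^2)}{\Delta'}&\text{if }\xi=0.
\end{cases}
\end{equation}

For any function $h$ on $X_S$, and for $\Re(s_i),\Re(w)>1$, we define
\begin{equation}\label{Z}
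Z_S(s,w;h)=\sum_{\chi\in\cX}h(\chi_S)\prod_{\fp\notin S}H_\fp(\chi_\fp;s,w)=\sum_{\chi\in\cX}\widehat h(\chi_S)\prod_{\fp\notin S}\widehat H_\fp(\chi_\fp;s,w).
\end{equation}
The two expansions agree by Lemma \ref{poisson}. The first Euler product contains the factor $\prod_iL^S(s_i,\chi)$, and the second contains $L^S(w,\chi)$. Outside the region of absolute convergence, these factors are understood by analytic continuation. The first expansion then converges for all $s_i\ne1$ once $\Re(w)$ is large. By the convexity bound, at $s_i=\half$ it converges for $\Re(w)>\frac32$.

When $k=1$, formulas \eqref{H} and \eqref{Hhat} differ only by the exchange of $x_1$ and $z$, so that
\begin{equation}\label{flip}
Z_S(s,w;h)=Z_S(w,s;\widehat h)\qquad(k=1).
\end{equation}

\vskip5pt
{\bf Functional equations and analytic continuation.} For $1\le i\le k$, let $\sigma_i$ replace $(s_i,w)$ by $(1-s_i,\,w+s_i-\half)$. Let $\sigma_0$ replace $w$ by $1-w$ and each $s_i$ by $s_i+w-\half$. These maps generate a Weyl group of type $A_{k+1}$, with simple roots $\alpha_0=w-\half$ and $\alpha_i=s_i-\half$. The positive roots are the $\alpha_i$ with $i\ge1$, and the sums $\alpha_0+\sum_{i\in I}\alpha_i$ with $I\subset\{1,\dots,k\}$. Put
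\[
\gamma_v(u,\chi)=q_v(\chi)^{\frac12-u}\,\frac{L_v(1-u,\chi)}{L_v(u,\chi)} .
\]
On functions on $X_S$, let $\sA(u)$ be multiplication by $\prod_{v\in S}\gamma_v(u,\cdot)$, and define $\sB(u)$ by $(\sB(u)h)^\wedge=\sA(u)\widehat h$. Both are tensor products of local operators. They are holomorphic for $\Re(u)<1$, and of polynomial growth on closed vertical strips in this half-plane.

\begin{prop}\label{cont} --- The product of $Z_S(s,w;h)$ with $\prod_\beta(\beta-\half)$, taken over the positive roots, extends to an entire function on $\CC^{k+1}$. It has polynomial growth when the real parts of the variables are bounded. We have
\begin{equation}\label{fe}
\begin{split}
Z_S(s,w;h)&=D^{\frac12-s_i}Z_S\big(\sigma_i(s,w);\sA(s_i)h\big)\qquad(1\le i\le k),\\
Z_S(s,w;h)&=D^{\frac12-w}Z_S\big(\sigma_0(s,w);\sB(w)h\big),
\end{split}
\end{equation}
and
\begin{equation}\label{res}
\Res_{w=1}Z_S(s,w;h)=\kappa_S\,\widehat h(1)\prod_{1\le i\le j\le k}\zeta^S(s_i+s_j).
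\end{equation}
\end{prop}

\begin{proof}
For $i\ge1$, the map $\sigma_i$ permutes the factors of $\Delta$, and fixes $mz^2$ and $(x_1+x_2)(1+pm)z^2$. The map $\sigma_0$ permutes the factors of $\Delta'$, exchanges $m$ with $pmz^2$, and fixes $mz$ and $(x_1+x_2)^2z$. Thus \eqref{H} and \eqref{Hhat} give
\begin{equation}\label{localfe}
H_\fp\big(\chi;\sigma_i(s,w)\big)=\gamma_\fp(s_i,\chi)H_\fp(\chi;s,w),\qquad
\widehat H_\fp\big(\chi;\sigma_0(s,w)\big)=\gamma_\fp(w,\chi)\widehat H_\fp(\chi;s,w).
\end{equation}

Let $U$ be the tube on which every positive root has real part greater than $10$. Let $V_i$ be the tube on which this holds for every positive root except possibly $\alpha_i$. It is convex and stable under $\sigma_i$. On $V_i$ with $i\ge1$ we have
\[
H_\fp=L_\fp(s_i,\chi)\,q_\fp(\chi)^{-w}\big(1+O(p^{-2})\big).
\]
On $V_0$, the function $\widehat H_\fp$ is $1+O(p^{-2})$ times $L_\fp(w,\chi)$ if $\chi$ is unramified, and $1+O(p^{-2})$ times $x_1+x_2$ if $\chi$ is ramified. In vertical strips we have
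\[
(u-1)L^S(u,\chi)\ll(1+|u|)^{O(1)}q(\chi)^{1+\max(0,\frac12-\Re(u))}.
\]
So one of the expansions \eqref{Z} converges on $V_i$, and $(\alpha_i-\half)Z_S$ is holomorphic there, with polynomial growth. The function $(Dq(\chi))^{u/2}\prod_vL_v(u,\chi)$ is invariant under $u\mapsto1-u$. Together with \eqref{localfe}, this proves the $i$-th equation in \eqref{fe} on $V_i$, term by term.

Now take a reduced word $\sigma_{i_1}\cdots\sigma_{i_r}$ for the longest element. Put $g_j=\sigma_{i_1}\cdots\sigma_{i_j}$, $\beta_j=\alpha_{i_j}\circ g_{j-1}^{-1}$ and $\Omega_j=g_{j-1}V_{i_j}$. The $\beta_j$ are the positive roots. On $\Omega_j$ we have $\Re(\beta_l)<0$ for $l<j$, and $\Re(\beta_l)>0$ for $l>j$. Define $Z_S$ on $\Omega_j$ by applying \eqref{fe} for $i_1,\dots,i_{j-1}$ in turn. The operators that occur are evaluated at $\half+\beta_l$ with $l<j$, where they are holomorphic. Hence $(\beta_j-\half)Z_S$ is holomorphic on $\Omega_j$, with polynomial growth.

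The definitions on $\Omega_j$ and $\Omega_{j+1}$ agree on $g_jU$, and so on the convex set $\Omega_j\cap\Omega_{j+1}$. Non-consecutive tubes are disjoint. The union of the $\Omega_j$ is connected and contains $U$ and $g_rU$, whose bases are translates of opposite open cones. Its convex hull is therefore $\CC^{k+1}$, and Bochner's tube theorem \cite{Bo} gives the continuation. The extension of a holomorphic function to the convex hull of a tube takes no new values. We apply this over bounded subsets of the base, after dividing by a large power of $(C+w)\prod_i(C+s_i)$ with $C$ large, and obtain the growth statement.

On $V_0$, the pole at $w=1$ comes only from $\chi=1$ in the second expansion. At $z=1/p$, formula \eqref{Hhat} reduces to $(1-p^{-1})\widehat H_\fp(1)=\prod_{i\le j}(1-x_ix_j)^{-1}$. This proves \eqref{res} for large $\Re(s_i)$, and hence in general.
\end{proof}

\vskip5pt
{\bf The mollified moments.} Fix a finite set of places $S_0$ containing those above $2$ and $\infty$, and an element $\chi^0\in X_{S_0}$. Let $h_0$ be the indicator function of $\chi^0$, and put
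\[
\cY=\{\chi\in\cX:\chi_{S_0}=\chi^0\},\qquad c_0=\kappa_{S_0}(\#X_{S_0})^{-1/2}.
\]
From now on all sums over ideals are restricted to integral ideals prime to $S_0$. For $\chi\in\cX$, let $|\chi|$ be the norm of the part of $\ff_\chi$ prime to $S_0$. Then $|\chi|\asymp q(\chi)$, and $q(\chi)/|\chi|$ is constant on $\cY$.

Lemma \ref{poisson} with $H_\fp=(1,0,p^{-w})$ gives
\[
\sum_{\chi\in\cY}|\chi|^{-w}=\sum_{\eta}\widehat h_0(\eta_{S_0})\frac{L^{S_0}(w,\eta)}{\zeta^{S_0}(2w)},
\]
where $\eta$ runs over the finitely many elements of $\cX$ unramified outside $S_0$. By the Wiener--Ikehara theorem,
\begin{equation}\label{count}
\#\{\chi\in\cY:|\chi|\le Q\}\sim c_0Q/\zeta^{S_0}(2).
\end{equation}

For $\chi\in\cY$, an ideal $\fa$, and $|a|<\frac14$, define
\[
\Lambda(a;\chi,\fa)=C(a)\,\big(|\chi|\N\fa^2\big)^{a/2}L^{S_0}(\half+a,\chi)\prod_{\fp^j\parallel\fa}P_j\big(p^{-\frac12-a},\chi(\fp)\big),
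\]
where
\[
C(a)=D^{a/2}\prod_{v\in S_0}q_v(\chi_v^0)^{a/2}\,\frac{L_v(\half+a,\chi_v^0)}{L_v(\half,\chi_v^0)}.
\]
By \eqref{Pj}, the expression $p^{ja}P_j(p^{-\frac12-a},\xi)$ is even in $a$. Therefore $\Lambda(a;\chi,\fa)$ is even in $a$. Its value at $a=0$ is real, and vanishes whenever $L(\half,\chi)$ does.

Fix $0<\theta<\half$ and a real function $f\in C_c^\infty(\RR)$ vanishing on $[\theta,\infty)$. Put $\ell=\log Q$ and $M=Q^\theta$. The mollifier is
\[
\cR(\chi,\fa)=\sum_{(\fm,\fa)=1}\frac{\lambda(\fm)\chi(\fm)}{\sqrt{\N\fm}},\qquad\lambda(\fm)=\mu(\fm)f\Big(\frac{\log\N\fm}{\ell}\Big).
\]
Fix also a smooth function $W:(0,\infty)\to[0,1]$ with compact support in $(0,1)$, and let $\widetilde W$ be its Mellin transform. We shall evaluate
\begin{align*}
\cM_1&=\sum_{\chi\in\cY}\sum_{\fa}\Lambda(0;\chi,\fa)\,\cR(\chi,\fa)\,W\Big(\frac{|\chi|\N\fa^2}{Q}\Big),\\
\cM_2&=\sum_{\chi\in\cY}\sum_{\fa,\fb}\Lambda(0;\chi,\fa)^2\,\cR(\chi,\fa\fb)^2\,W\Big(\frac{|\chi|\N(\fa\fb)^2}{Q}\Big).
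\end{align*}
Unless stated otherwise, implied constants may depend on $F$, $S_0$, $f$, $W$ and $\epsilon$.

For $a=(a_1,\dots,a_k)$ near $0$ put $\bar a=\half\sum a_i$, and let
\[
\cD_k(a,w)=\sum_{\chi\in\cY}\sum_{\fa,\fb}\frac{\cR(\chi,\fa\fb)^k\prod_{i=1}^k\Lambda(a_i;\chi,\fa)}{\big(|\chi|\N(\fa\fb)^2\big)^{w}},
\]
where only $\fb=(1)$ is allowed when $k=1$. This function is even in each $a_i$. Expanding the mollifier and comparing with \eqref{Hdef}, we get
\begin{equation}\label{DZ}
\cD_k(a,w)=\sum_{\fm_1,\dots,\fm_k}\ \prod_{i=1}^k\frac{C(a_i)\lambda(\fm_i)}{\sqrt{\N\fm_i}}\cdot Z_S\Big(\half+a,\,w-\bar a;\ h_0\otimes\bigotimes_{\fp^j\parallel\fm_1\cdots\fm_k}h_{\fp,j}\Big).
\end{equation}
Here $S$ consists of $S_0$ and the primes dividing $\fm_1\cdots\fm_k$, and
\[
h_{\fp,j}(\chi)=\chi(\fp)^j\prod_{i=1}^kL_\fp(\half+a_i,\chi)\qquad(1\le j\le k).
\]
The sum over $\fb$ accounts for the factor $(1-pmz^2)^{-1}$ in \eqref{Hdef}. By Proposition \ref{cont}, the only possible pole of $\cD_k(0,w)$ is at $w=1$. Mellin inversion and a shift of contour give
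\begin{equation}\label{split}
\cM_k=\Res_{w=1}\big(\widetilde W(w)Q^w\cD_k(0,w)\big)+E_k,\qquad E_k=\frac1{2\pi i}\int_{(-1)}\widetilde W(w)Q^w\cD_k(0,w)\,dw.
\end{equation}

\vskip5pt
{\bf The residue at $w=1$.} Write $f_0=f(0)$ and $f_1=f'(0)$, and put
\[
I_1(f)=f_0-\half f_1,\qquad I_2(f)=I_1(f)^2+\frac1{24}\int_0^\infty f''(y)^2\,dy .
\]

\begin{prop}\label{main} --- As $Q\to\infty$, the residue in \eqref{split} equals
\[
\big(c_0\,\widetilde W(1)\,G_k\,I_k(f)+o(1)\big)\,Q .
\]
The constant $G_k$ depends only on $k$, $F$ and $S_0$, and has the form $\prod_{\fp\notin S_0}(1+O(p^{-2}))$ with an absolute implied constant.
\end{prop}

\begin{proof}
The function
\[
\rho(a)=\frac1{2\pi i}\oint_{|w-1|=1/4}\widetilde W(w)Q^w\cD_k(a,w)\,dw
\]
is holomorphic near $a=0$, and we must compute $\rho(0)$. This is the mean of $\rho(a/\ell)$ over the torus $|a_j|=j$, $1\le j\le k$. For small $a$ with $a_j\ne0$ and $a_1\ne\pm a_2$, the possible poles of $\cD_k(a,w)$ are simple and lie at $w=1+\half\sum\pm a_j$. Let $T(a)$ be the residue of the integrand at $w=1+\bar a$. Since $\cD_k$ is even in each $a_j$,
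\[
\rho(a)=\sum_{\pm}T(\pm a_1,\dots,\pm a_k).
\]

Put $\Phi(u)=\int f(y)e^{uy}\,dy$. This function is entire, decays rapidly on vertical lines, and satisfies
\begin{equation}\label{inv}
f(y)=\frac1{2\pi i}\int_{(3)}\Phi(u)e^{-uy}\,du .
\end{equation}
We therefore first compute the residue of \eqref{DZ} at $w=1+\bar a$, term by term, with $\lambda(\fm_j)$ replaced by $\mu(\fm_j)\N\fm_j^{-u_j}$. Write $x_i=p^{-\frac12-a_i}$ and $v_j=p^{-\frac12-u_j}$. By \eqref{res}, the sum of the residues is $c_0\prod_iC(a_i)\prod_{i\le j}\zeta^{S_0}(1+a_i+a_j)$ times
\[
\prod_{\fp\notin S_0}\bigg(1+\Big(1-\frac1p\Big)\prod_{i\le j}(1-x_ix_j)\cdot\frac12\sum_{\xi=\pm1}\frac{\prod_j(1-\xi v_j)-1}{\prod_i(1-\xi x_i)}\bigg).
\]
The sum converges absolutely when $\Re(u_j)>\max_i|a_i|$. If all $a_i$ and $u_j$ have real part at least $-\frac1{10}$, the factor at $\fp$ is
\[
1+\sum_{i<j}v_iv_j-\sum_{i,j}x_iv_j+O(p^{-3/2}),
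\]
and the error is $O(p^{-2})$ at $a=u=0$. The sum of the residues is thus
\begin{equation}\label{zetas}
c_0\,G_k(a,u)\,\frac{\prod_{i\le j}\zeta^{S_0}(1+a_i+a_j)\prod_{i<j}\zeta^{S_0}(1+u_i+u_j)}{\prod_{i,j}\zeta^{S_0}(1+a_i+u_j)} .
\end{equation}
Here $G_k(a,u)$ is holomorphic and bounded for $|a_i|<\frac1{10}$ and $\Re(u_j)>-\frac1{10}$, and $G_k=G_k(0,0)$ has the stated form.

Replace $(a,u)$ by $(a/\ell,u/\ell)$, where $|a_j|=j$ and $\Re(u_j)=3$. There are $k^2$ zeta factors in the numerator of \eqref{zetas} and $k^2$ in the denominator. So, as $Q\to\infty$, their quotient tends to the expression obtained on replacing each $\zeta^{S_0}(1+b/\ell)$ by $1/b$. The quotient is also bounded by a fixed power of $1+\max|u_j|$. Indeed, for $\max|u_j|\le\ell^{1/2}$ this follows from the Laurent expansion, and otherwise each factor contributes $O(\ell)$. By \eqref{inv} and dominated convergence,
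\[
T(a/\ell)=\big(c_0\widetilde W(1)G_k\,t_k(a)+o(1)\big)Q
\]
uniformly on the torus, where
\[
t_1(a)=e^{a/2}\,\frac{af_0-f_1}{2a},\qquad
t_2(a)=\frac{e^{(a_1+a_2)/2}}{4a_1a_2(a_1+a_2)}\int_0^\infty\big(f''-(a_1+a_2)f'+a_1a_2f\big)^2\,dy .
\]
For $t_2$ we have used $(u_1+u_2)^{-1}=\int_0^\infty e^{-(u_1+u_2)y}\,dy$.

The function $t_1(a)+t_1(-a)$ is entire, with value $I_1(f)$ at $0$. For $k=2$, put $b=a_1+a_2$, $b'=a_1-a_2$ and $\varpi=a_1a_2$. Integration by parts shows that the integral in $t_2$ is
\[
J-2\varpi f_0f_1+b(f_1^2+\varpi f_0^2),\qquad J=\int_0^\infty\big(f''^2+(a_1^2+a_2^2)f'^2+\varpi^2f^2\big)\,dy ,
\]
and $J$ is even in each $a_j$. It follows that
\[
\sum_\pm t_2(\pm a_1,\pm a_2)=\frac{\Psi(b,\varpi)-\Psi(b',-\varpi)}{4\varpi},
\]
where, with $J$ regarded as a parameter,
\[
\Psi(b,\varpi)=(J-2\varpi f_0f_1)\frac{2\sinh(b/2)}{b}+2(f_1^2+\varpi f_0^2)\cosh(b/2).
\]
Now $\Psi$ is an entire function of $b^2$ and $\varpi$, and $b^2-b'^2=4\varpi$. So the sum is entire in $a$, and its value at $a=0$ is
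\[
\frac1{24}\int_0^\infty f''^2\,dy+\frac14f_1^2-f_0f_1+f_0^2=I_2(f).
\]
Averaging over the torus proves the proposition.
\end{proof}

\section{The Large Sieve}\label{Sieve}

{\bf Mean values of quadratic characters.} We use the following theorem of Goldmakher and Louvel \cite[Theorem~1.1 and Section~2]{GL}, which extends Heath-Brown's inequality \cite{HB}. There is an ideal $\fc$, divisible by all primes above $2$, with the following property. To each square-free ideal $\fa$ prime to $\fc$ one can attach $\chi_\fa\in\cX$, of conductor $\fa$ times a divisor of $\fc$, so that
\begin{equation}\label{GL}
\sideset{}{^*}\sum_{\N\fa\le R}\Big|\sideset{}{^*}\sum_{\N\fn\le N}b_\fn\chi_\fa(\fn)\Big|^2\ll(RN)^\epsilon(R+N)\sideset{}{^*}\sum_{\N\fn\le N}|b_\fn|^2
\end{equation}
for all $R,N\ge1$ and all complex $b_\fn$. The stars restrict the sums to square-free ideals prime to $\fc$. (This is the dual form of the inequality stated in \cite{GL}.)

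Throughout this section we assume that $S_0$ contains the primes dividing $\fc$, and all primes of norm below a sufficiently large absolute constant.

\begin{lem}\label{ls} --- Let $\fg$ be square-free and prime to $S_0$, let $R,N\ge1$, and let $|b_\fn|\le1$. Then
\begin{equation}\label{ls1}
\sum_{\substack{\chi\in\cX,\ |\chi|\le R\\ \fg\mid\ff_\chi}}\Big|\sum_{\N\fn\le N}\frac{b_\fn\chi(\fn)}{\sqrt{\N\fn}}\Big|^2\ll(RN)^\epsilon\Big(\frac R{\N\fg}+N\Big).
\end{equation}
Moreover,
\begin{equation}\label{fourth}
\sum_{\chi\in\cX,\ |\chi|\le R}|L(\half,\chi)|^4\ll R^{1+\epsilon}.
\end{equation}
\end{lem}

\begin{proof}
Each $\chi$ in \eqref{ls1} is of the form $\eta\chi_\fg\chi_\fa$, where $\fa$ is prime to $\fg$, $\N\fa\le R/\N\fg$, and $\eta$ is one of the finitely many characters unramified outside $S_0$. Absorb $\eta(\fn)\chi_\fg(\fn)$ into $b_\fn$, and write $\fn=\fn_1\fn_2^2$ with $\fn_1$ square-free. Cauchy's inequality in $\fn_2$, with weights $1/\N\fn_2$, reduces \eqref{ls1} to \eqref{GL}.

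For \eqref{fourth}, truncate the approximate functional equation at $\N\fn\le R^{\frac12+\epsilon}$, and separate $\fn$ from $q(\chi)$ by Mellin inversion. After the part of $\fn$ supported on $S_0$ has been factored out, H\"older's inequality leaves the fourth moment of a Dirichlet polynomial of length $R^{\frac12+\epsilon}$. We apply \eqref{ls1} to its square.
\end{proof}

\vskip5pt
{\bf The dual series.} We now set $a=0$ and write $\sigma=\Re(w)$. For $k=2$, the reflections $\sigma_0,\sigma_1,\sigma_2,\sigma_0$, applied in this order, act by
\[
(\half,\half,w)\mapsto(w,w,1-w)\mapsto(1-w,w,\half)\mapsto(1-w,1-w,w)\mapsto(\half,\half,1-w).
\]
At each step the variable being reflected equals $w$. For $k=1$ we apply $\sigma_0$, then $\sigma_1$, and then \eqref{flip}. Abbreviating $\sA=\sA(w)$ and $\sB=\sB(w)$, we obtain from \eqref{fe}
\begin{equation}\label{long}
Z_S(\half,w;h)=D^{k(1-2w)}Z_S(\half,1-w;h^*),\qquad
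h^*=\begin{cases}(\sA\sB h)^\wedge&\text{if }k=1,\\ \sB\sA^2\sB h&\text{if }k=2.\end{cases}
\end{equation}
The map $h\mapsto h^*$ respects tensor products.

For $\fp\notin S_0$ and $\sigma\le\half$, formula \eqref{H} gives
\begin{equation}\label{Hdual}
H_\fp(\chi;\half,1-w)=q_\fp(\chi)^{w-1}L_\fp(\half,\chi)^k\big(1+O(p^{2\sigma-2})\big).
\end{equation}
This is non-zero by our assumption on $S_0$. We may therefore define
\[
r_{\fp,j}(\chi,w)=\frac{h_{\fp,j}^*(\chi_\fp)}{p^{j(1-2w)}H_\fp(\chi_\fp;\half,1-w)}
\]
and
\[
\cR_k^*(\chi,w)=\sum_{\fm_1,\dots,\fm_k}\ \prod_{i=1}^k\lambda(\fm_i)\N\fm_i^{\frac12-2w}\prod_{\fp^j\parallel\fm_1\cdots\fm_k}r_{\fp,j}(\chi,w).
\]
Both are holomorphic for $\sigma<\half$. Insert \eqref{long} into \eqref{DZ}, and use the first expansion in \eqref{Z}. On the line $\sigma=-1$ this gives
\begin{equation}\label{dual}
\cD_k(0,w)=\sum_{\chi\in\cX}\Theta(\chi,w)\,L(\half,\chi)^k\,|\chi|^{w-1}\,\cR_k^*(\chi,w).
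\end{equation}
The function $\Theta$ collects $D^{k(1-2w)}$, the factors at $S_0$, and the product over $\fp\notin S_0$ of the last factor in \eqref{Hdual}. It is holomorphic for $\sigma<\half$. For $-1\le\sigma\le\half-\epsilon$ it is $\ll(1+|w|)^{O(1)}$, uniformly in $\chi$.

\begin{lem}\label{local} --- Let $\fp\notin S_0$ and $0\le\sigma\le\half$. There is a number $\nu_\fp=\nu_\fp(w)\ll1$, independent of $\chi$, such that
\[
r_{\fp,1}(\chi,w)=\nu_\fp\,\chi(\fp)+O(p^{-\frac12}),\qquad r_{\fp,2}(\chi,w)\ll1
\]
when $\chi$ is unramified at $\fp$. When $\chi$ is ramified at $\fp$, we have $r_{\fp,j}(\chi,w)\ll p^{\frac12}$. The implied constants are absolute.
\end{lem}

\begin{proof}
Put $y=p^{-\frac12}$, $\tau=p^{\frac12-w}$ and $t=|\tau|$, so that $1\le t\le y^{-1}$. We have $\gamma_\fp(w,\cdot)=(g,g',\tau)$, where
\[
g=\frac{1-p^{-1}}{1-p^{2w-2}}\ll1,\qquad g'=\frac{p^{w-1}-p^{-w}}{1-p^{2w-2}}\ll yt .
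\]
By \eqref{swap}, the local operators are
\begin{equation}\label{ops}
\sA(e,o,r)=(ge+g'o,\ g'e+go,\ \tau r),\qquad \sB(e,o,r)=(ge+g'r,\ \tau o,\ g'e+gr).
\end{equation}
We record componentwise upper bounds, using $yt\le1$. Starting from $h_{\fp,1}$, they are
\[
(y,1,0)\xrightarrow{\ \sB\ }(y,t,y^2t)\xrightarrow{\ \sA\ }(yt^2,t,y^2t^2)\xrightarrow{\ \sA\ }(yt^2,t,y^2t^3)\xrightarrow{\ \sB\ }(yt^2,t^2,y^2t^3).
\]
Thus $h_{\fp,1}^*\ll(yt^2,t^2,t)$ for $k=2$. The same bound holds for $k=1$, on applying \eqref{swap} to the third triple. Starting from $h_{\fp,2}$, the bounds are
\[
(1,y,0)\xrightarrow{\ \sB\ }(1,yt,yt)\xrightarrow{\ \sA^2\ }(1,yt,yt^3)\xrightarrow{\ \sB\ }(t^2,yt^2,yt^3).
\]
By \eqref{Hdual}, the reciprocal of $H_\fp(\chi;\half,1-w)$ is $1+O(y)$ for unramified $\chi$, and $O(t/y)$ for ramified $\chi$. The lemma follows on dividing by $\tau^{2j}$. For $\nu_\fp$ we take $\tau^{-2}$ times the middle component of $h_{\fp,1}^*$.
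\end{proof}

\vskip5pt
{\bf Estimation of the error terms.} A termwise bound for $\cR_2^*$ would restrict us to $\theta<\frac13$. The next proposition recovers the cancellation in its two variables.

\begin{prop}\label{meansquare} --- Fix $B\ge1$. Uniformly for $0\le\sigma<\half$ and $1\le R\le Q^B$, we have
\[
\sum_{\chi\in\cX,\ |\chi|\le R}|\cR_2^*(\chi,w)|^2\ll_B Q^\epsilon M^{4-8\sigma}(R+M^2).
\]
\end{prop}

\begin{proof}
Put $\nu(\fn)=\mu(\fn)^2\prod_{\fp\mid\fn}\nu_\fp$. Define a multiplicative function $c_\chi(\fe_1,\fe_2)$ by
\begin{equation}\label{conv}
\sum_{i,j\ge0}c_\chi(\fp^i,\fp^j)T_1^iT_2^j=\frac{1+r_{\fp,1}(\chi,w)(T_1+T_2)+r_{\fp,2}(\chi,w)T_1T_2}{(1+\nu_\fp\chi(\fp)T_1)(1+\nu_\fp\chi(\fp)T_2)} .
\end{equation}
Then
\[
\cR_2^*(\chi,w)=M^{2-4w}\sum_{\N\fe_1,\N\fe_2\le M}\frac{c_\chi(\fe_1,\fe_2)}{\sqrt{\N(\fe_1\fe_2)}}\,Y_{\fe_1}(\chi)Y_{\fe_2}(\chi),
\]
where
\[
Y_\fe(\chi)=\sum_{\N\fn\le M/\N\fe}\lambda(\fe\fn)\Big(\frac{\N(\fe\fn)}M\Big)^{1-2w}\nu(\fn)\frac{\chi(\fn)}{\sqrt{\N\fn}} .
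\]
The coefficient of $\chi(\fn)/\sqrt{\N\fn}$ in $Y_\fe$ is $O(Q^\epsilon)$ and does not depend on $\chi$.

Let $\omega_\chi(\fe_1,\fe_2)=|c_\chi(\fe_1,\fe_2)|/\sqrt{\N(\fe_1\fe_2)}$, which is symmetric in $\fe_1,\fe_2$. Suppose first that $\chi$ is unramified at $\fp$. By Lemma \ref{local}, the right-hand side of \eqref{conv} is
\[
1+\frac{O(p^{-\frac12})(T_1+T_2)+O(1)T_1T_2}{(1+\nu_\fp\chi(\fp)T_1)(1+\nu_\fp\chi(\fp)T_2)} .
\]
It depends on $\chi$ only through the sign $\chi(\fp)$. Taking the larger of the two values of each $\omega_\chi(\fp^i,\fp^j)$, we get a majorant $\omega(\fp^i,\fp^j)$ independent of $\chi$, with $\sum_{i,j}\omega(\fp^i,\fp^j)=1+O(p^{-1})$. Its multiplicative extension satisfies
\[
\sum_{\N\fe_1,\N\fe_2\le M}\omega(\fe_1,\fe_2)\ll Q^\epsilon .
\]
Suppose next that $\chi$ is ramified at $\fp$. Then the denominator in \eqref{conv} is $1$. So $\omega_\chi(\fp^i,\fp^j)$ vanishes unless $i,j\le1$, and in that case it is $O(1)$ by Lemma \ref{local}.

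By the divisor bound for $\ff_\chi$, the total mass of $\omega_\chi$ on $\N\fe_1,\N\fe_2\le M$ is $O(Q^\epsilon)$. We apply Cauchy's inequality, and then $2|Y_{\fe_1}Y_{\fe_2}|^2\le|Y_{\fe_1}|^4+|Y_{\fe_2}|^4$. Separating the parts of $\fe_1$ and $\fe_2$ that divide $\ff_\chi$, we obtain
\[
|\cR_2^*(\chi,w)|^2\ll Q^\epsilon M^{4-8\sigma}\sum_{\substack{\fg\mid\ff_\chi\\ \N\fg\le M}}\ \sum_{\N\fe_1,\N\fe_2\le M}\omega(\fe_1,\fe_2)\,|Y_{\fg\fe_1}(\chi)|^4 .
\]
The Dirichlet polynomial $Y_{\fg\fe_1}^2$ has length at most $(M/\N\fg)^2$. By \eqref{ls1}, the sum of $|Y_{\fg\fe_1}(\chi)|^4$ over $|\chi|\le R$ with $\fg\mid\ff_\chi$ is
\[
\ll Q^\epsilon\Big(\frac R{\N\fg}+\frac{M^2}{\N\fg^2}\Big).
\]
It remains to sum over $\fg$, $\fe_1$ and $\fe_2$.
\end{proof}

\begin{prop}\label{error} --- The error terms in \eqref{split} satisfy
\[
E_1\ll Q^\epsilon M^{\frac32},\qquad E_2\ll Q^{\frac12+\epsilon}M .
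\]
\end{prop}

\begin{proof}
We integrate \eqref{dual} term by term. The rapid decay of $\widetilde W$ absorbs the growth of $\Theta$.

On the line $\sigma=-1$, formulas \eqref{Hdual} and \eqref{ops} give $r_{\fp,j}\ll p^{O(1)}$, and so $\cR_k^*\ll M^{O(1)}$. By \eqref{fourth}, the characters with $|\chi|>Q^B$ contribute $O(1)$ if $B$ is a large enough constant. We split the remaining characters into dyadic ranges $R/2<|\chi|\le R$. For each range, the line of integration may be moved to any $\sigma\in[0,\half-\epsilon]$.

For $k=1$ we take $\sigma=0$. Lemma \ref{local} gives
\[
\cR_1^*(\chi,w)\ll Q^\epsilon\sum_{\fg\mid\ff_\chi}\N\fg^{\frac12}\sum_{\substack{\N\fm\le M\\ \fg\mid\fm}}\N\fm^{\frac12}\ll Q^{2\epsilon}M^{\frac32}.
\]
By \eqref{fourth} we have $\sum_{|\chi|\le R}|L(\half,\chi)|\ll R^{1+\epsilon}$, and the bound for $E_1$ follows.

For $k=2$, we use Cauchy's inequality, \eqref{fourth} and Proposition \ref{meansquare}. A dyadic range contributes
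\[
\ll Q^{\sigma+\epsilon}R^{\sigma-\frac12}M^{2-4\sigma}(R+M^2)^{\frac12}.
\]
If $R\ge M^2$, the choice $\sigma=0$ gives $Q^\epsilon M^2$. If $R<M^2$, the choice $\sigma=\half-\epsilon$ gives $Q^{\frac12+O(\epsilon)}M$. Since $M\le Q^{\frac12}$, this proves the bound for $E_2$.
\end{proof}

\section{Proofs of Main Theorems}\label{Proofs}

{\bf Proof of Theorem \ref{A}.} Take $S_0\supset\Sigma$ satisfying the assumptions of Section \ref{Sieve}. The characters with the prescribed components at $\Sigma$ form a finite disjoint union of sets $\cY$, and $q(\chi)/|\chi|$ is constant on each of these. The asymptotic for $\#\cX_\Sigma(Q)$ therefore follows from \eqref{count}.

Fix one of the sets $\cY$, and let $N(Q)$ be the number of $\chi\in\cY$ with $|\chi|\le Q$ and $L(\half,\chi)\ne0$. Since $\theta<\half$, Propositions \ref{main} and \ref{error} give
\[
\cM_k=\big(c_0\widetilde W(1)G_kI_k(f)+o(1)\big)Q\qquad(k=1,2).
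\]
By \eqref{count}, the number of pairs $(\chi,\fa)$ with $\chi\in\cY$, $\fa\ne(1)$ and $|\chi|\N\fa^2\le Q$ is $(c_0\delta+o(1))Q$, where $\delta=1-1/\zeta^{S_0}(2)$. So $\cM_1$ has at most $N(Q)+(c_0\delta+o(1))Q$ non-zero terms. Every term of $\cM_2$ is non-negative, so the part with $\fb=(1)$ is at most $\cM_2$. Cauchy's inequality gives
\[
\cM_1^2\le\cM_2\cdot\big(N(Q)+(c_0\delta+o(1))Q\big).
\]
Provided that $\widetilde W(1)>0$ and $I_2(f)>0$, we deduce that
\begin{equation}\label{cs}
\liminf_{Q\to\infty}\frac{N(Q)}{c_0Q}\ge\widetilde W(1)\,\frac{G_1^2}{G_2}\cdot\frac{I_1(f)^2}{I_2(f)}-\delta .
\end{equation}

Integration by parts gives $I_1(f)=\int_0^\theta(y+\half)f''(y)\,dy$. The restriction of $f''$ to $[0,\theta]$ may be any smooth function vanishing near $\theta$, so we can let it tend to $y+\half$ in $L^2[0,\theta]$. Then $I_1(f)$ and $\int_0^\infty f''^2\,dy$ both tend to $\frac1{24}\big((1+2\theta)^3-1\big)$, and
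\[
\frac{I_1(f)^2}{I_2(f)}\longrightarrow1-\frac1{(1+2\theta)^3}.
\]
We next let $\theta\to\half$ and $\widetilde W(1)\to1$. By \eqref{cs} and \eqref{count}, the characters with $L(\half,\chi)\ne0$ have lower density at least
\[
\frac78\cdot\frac{G_1^2}{G_2}-\delta
\]
in $\cY$. This bound does not depend on $\chi^0$, so it holds for the union of the sets $\cY$ as well. Finally, as $S_0$ exhausts the places of $F$, we have $G_1,G_2\to1$ and $\delta\to0$. \qed

\vskip10pt
{\bf Proof of Theorem \ref{B}.} The summation over base fields follows \cite{CDO,Kl}. In this proof, implied constants depend only on $n$ and $\epsilon$. Let $F$ have degree $n$ and absolute discriminant $D_F$. Let $N_F(Q)$ count its non-trivial quadratic characters with $q(\chi)\le Q$, and let $N_F'(Q)$ count those that also satisfy $L(\half,\chi)\ne0$. By Theorem \ref{A}, there is a constant $c_F>0$ with
\[
N_F(Q)\sim c_FQ,\qquad\liminf_{Q\to\infty}N_F'(Q)/Q\ge\tfrac78c_F .
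\]

We also need a uniform upper bound. Two quadratic characters of the same conductor differ by one that is unramified outside $2\infty$. The number of the latter is at most a constant times the class number, hence $\ll D_F^{1/2+\epsilon}$. The convexity bound for $\zeta_F$ shows that there are $\ll D_F^{1/4+\epsilon}Q$ integral ideals of norm at most $Q$. Thus $N_F(Q)\ll D_F^{3/4+\epsilon}Q$ for all $Q>0$.

Since $|\mathrm{disc}\,K|=D_F^2\,q(\chi)$, the number of towers is $\sum_FN_F(X/D_F^2)$. For $n\le5$ there are $O(T)$ fields of degree $n$ with $D_F\le T$, by \cite{DH,Bh}. Therefore $\sum_FD_F^{-5/4+\epsilon}$ converges. Dominated convergence and Fatou's lemma now give
\[
\lim_{X\to\infty}\frac1X\sum_FN_F\Big(\frac X{D_F^2}\Big)=\sum_F\frac{c_F}{D_F^2}<\infty,\qquad
\liminf_{X\to\infty}\frac1X\sum_FN_F'\Big(\frac X{D_F^2}\Big)\ge\frac78\sum_F\frac{c_F}{D_F^2}.
\]
This is the first assertion.

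When $n=2$, the abelian quartic fields account for $O(X^{\frac12+\epsilon})$ towers, see \cite{Wr}. In every other tower $K$ is a $D_4$-field, $F$ is its unique quadratic subfield, and $\zeta_K(s)/\zeta_F(s)=L(s,\rho_K)$. Each isomorphism class of $D_4$-fields arises from exactly two towers, and the second assertion follows. \qed

\end{document}
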